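\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem*{asphericity}{Asphericity Theorem}
\newtheorem*{fixedpoint}{Fixed Point Theorem}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}

\begin{document}

\title{Finite Aspherical Presentations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finitely presented group of geometric dimension two has a finite aspherical presentation, and we extend this to groups acting on contractible 2-complexes with nontrivial stabilizers. The proofs rest on the recent solution of Whitehead's asphericity conjecture by Bartholdi, Ionin, Kuzminskiy and Mikhailov.
\end{abstract}
\maketitle

\section{Introduction}

In 1957 Eilenberg and Ganea showed that a group $G$ of cohomological dimension $n\geq 3$ has an $n$-dimensional $K(G,1)$ \cite{EG}. By work of Wall \cite{wall}, if $G$ also has a finite $K(G,1)$ then it has one which is both finite and $n$-dimensional; see \cite[Theorem VIII.7.1]{brownbook}. Their method leaves the following question in dimension two. If $G$ has a finite presentation, and also has an aspherical presentation, must it have a presentation which is both finite and aspherical? Some authors avoid the question by making finiteness part of the definition of geometric dimension two, as in \cite{hillman}.

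The homological approach breaks down in this dimension, where there are now counterexamples to both the Eilenberg--Ganea conjecture \cite{openaiEG} and Wall's $D(2)$ problem \cite{openaiD2}. Positive answers have been obtained for special classes of complexes using the towers of Papakyriakopoulos and Howie \cite{howie}. Gersten treated negatively curved complexes \cite{gersten}, and Hanlon and Mart\'\i nez-Pedroza treated proper actions on diagrammatically reducible complexes \cite{HMP}.

Here we answer the question affirmatively for all groups. We also determine when an action on a contractible 2-complex with finite edge stabilizers is equivalent to a cocompact one, and we obtain cocompact actions with no restriction at all on the stabilizers.

The deep input is Whitehead's asphericity conjecture, proved in a recent preprint of Bartholdi, Ionin, Kuzminskiy and Mikhailov \cite{BIKM}. The observation that this makes asphericity persist up a tower was used by Sadofschi Costa to find fixed points for finite groups \cite{SC2}. For an infinite group we start with a simply-connected complex built from a presentation, as in \cite{HMP}. The usual counting argument for termination of the tower is not available when stabilizers are arbitrary, so we take instead a minimal equivalence relation with aspherical quotient. This quotient may have unwanted vertex stabilizers. When edge stabilizers are finite we show that these are virtually free, and remove them.

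To state the results we fix some terminology. A {\it 2-complex} is a CW-complex of dimension at most two, not assumed to be locally finite. A group has {\it geometric dimension at most two} if it is the fundamental group of an aspherical 2-complex, and a presentation is {\it aspherical} if its presentation complex is. A {\it $G$-complex} is a $G$-CW-complex, so that an element which preserves a cell fixes it pointwise. It is {\it cocompact} if it has finitely many orbits of cells.

\begin{theorem}\label{finite}
Every finitely presented group of geometric dimension at most two has a finite aspherical presentation. Equivalently, every aspherical 2-complex with finitely presented fundamental group is homotopy equivalent to a finite 2-complex.
\end{theorem}

This supplies the case which is missing from Wall's theorem:

\begin{corollary}\label{dimension}
If a group $G$ has a finite $K(G,1)$ and also a $K(G,1)$ of dimension $n$, then it has a finite $K(G,1)$ of dimension at most $n$.
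\end{corollary}

It also determines the deficiency in terms of the Betti numbers:

\begin{corollary}\label{deficiency}
Let $G$ be finitely presented, of geometric dimension at most two. Then $G$ has deficiency $b_1(G)-b_2(G)$, and a finite presentation of $G$ is aspherical if and only if it has this deficiency.
\end{corollary}

Following \cite{HMP}, we call a $G$-complex {\it almost proper} if all cells of positive dimension have finite stabilizers. We say $G$ is {\it finitely presented relative to} subgroups $H_1,\ldots,H_m$ if there is a finite set $S\subset G$ for which the natural map
$$H_1*\cdots*H_m*F(S)\to G$$
is onto, with kernel the normal closure of a finite set. For $m=0$ this means that $G$ is finitely presented.

\begin{theorem}\label{core}
Let $X$ be a contractible, almost proper $G$-complex of dimension at most two, and let $\Sigma$ be the set of vertices with infinite stabilizer. The following are equivalent:
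\begin{enumerate}
\item $X$ is $G$-homotopy equivalent to a cocompact, almost proper $G$-complex of dimension at most two.
\item $\Sigma$ consists of finitely many orbits, and $G$ is finitely presented relative to the stabilizers of a set of orbit representatives.
\end{enumerate}
\end{theorem}

When $\Sigma$ is empty this gives:

\begin{corollary}\label{proper}
If a finitely presented group $G$ acts with finite stabilizers on a contractible 2-complex, then $G$ has a cocompact classifying space for proper actions of dimension at most two. In particular $G$ has finitely many conjugacy classes of finite subgroups, and their normalizers are finitely presented.
\end{corollary}

Both theorems come from the next one, which is a two-dimensional counterpart of Dunwoody's resolution of an action on a tree \cite{dunwoody85}. By an {\it immersion} we mean a simplicial map which is injective on the closed star of each vertex.

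\begin{theorem}\label{resolution}
Let $X$ be a contractible simplicial $G$-complex of dimension at most two. Suppose that $G$ is finitely presented relative to $H_1,\ldots,H_m$, and that $H_i$ fixes a vertex $x_i$. Then there is a contractible, cocompact simplicial $G$-complex $Y$ of dimension at most two, with an equivariant immersion $p\colon Y\to X$, such that each $H_i$ fixes a vertex $y_i\in p^{-1}(x_i)$.
\end{theorem}

\begin{corollary}\label{factor}
Let $G$ be a finitely presented group.
\begin{enumerate}
\item Every homomorphism from $G$ to a group of geometric dimension at most two factors through a quotient of $G$ which has a finite aspherical presentation.
\item If $G$ acts on a contractible 2-complex with virtually polycyclic stabilizers, then $G$ is of type $F_\infty$.
\end{enumerate}
\end{corollary}

\section{The Asphericity Theorem}\label{tools}

Recall that a group is {\it locally indicable} if each nontrivial finitely generated subgroup maps onto $\Z$. All of our results depend on the following theorem, whose proof uses the solution of the Kervaire--Laudenbach--Howie conjecture in \cite{openaiKLH}.

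\begin{asphericity}{\bf \cite[Corollaries B and C]{BIKM}}
A connected subcomplex $K$ of an aspherical 2-complex $X$ is aspherical. If $X$ is contractible, then $\pi_1(K)$ is locally indicable.
\end{asphericity}

Theorems~\ref{finite} and \ref{resolution} use only the first assertion. For Theorem~\ref{core} we need the second, together with three further results.

The first of these concerns finite complexes. The existence of a fixed point is due to Sadofschi Costa and Piterman \cite{SC1,PSC}, and relies on the classification of finite simple groups. Acyclicity is due to Aschbacher and Segev \cite{AS}; see also \cite[Theorem 4.1]{OS}.

\begin{fixedpoint}
Let $F$ be a finite group and $Y$ a finite contractible $F$-complex of dimension at most two. Then $Y^F$ is non-empty and acyclic over $\Z$.
\end{fixedpoint}

The second is K. S. Brown's presentation for a group acting on a simply-connected complex \cite{brown84}. The group is obtained from the free product of the vertex stabilizers, one for each orbit, by adding a generator for each orbit of edges and imposing relations. There is a relation for each edge of a maximal tree in the quotient, a relation for each element of the stabilizer of each representative edge, and a relation for each orbit of 2-cells. If the complex is cocompact and almost proper, there are only finitely many of these. The group is then finitely presented relative to the infinite vertex stabilizers, one for each orbit.

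The third is Dunwoody's theorem that a group of cohomological dimension at most one over $\Q$ acts on a tree with finite stabilizers \cite{dunwoody79}.

We will always be free to assume that a contractible $G$-complex of dimension at most two is simplicial. To arrange this, choose a 2-cell from each orbit and homotope its attaching map to an edge-path, within the subgraph fixed by its stabilizer. The path is not constant, since $H_2=0$. Extend these homotopies equivariantly, and subdivide. This changes neither the $G$-homotopy type nor the set of stabilizers, and it preserves almost properness.

\section{Constructions}

\subsection{A simply-connected complex}\label{source}
Let $G$, $X$, $H_i$ and $x_i$ be as in Theorem~\ref{resolution}. We first construct a simply-connected, cocompact simplicial $G$-complex $Z$ with an equivariant simplicial map $f\colon Z\to X$. Simplicial maps are allowed to collapse simplices.

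Write $G=\Phi/N$, where $\Phi=H_1*\cdots*H_m*F(S)$, the set $S$ is finite, and $N$ is the normal closure of a finite set. Let $\Lambda$ be the graph with vertex set
$$G\sqcup G/H_1\sqcup\cdots\sqcup G/H_m,$$
with an edge from $g$ to $gs$ for each $g\in G$ and $s\in S$, and with an edge from $g$ to $gH_i$ for each $g\in G$ and each $i$. The same construction applied to $\Phi$ gives a Bass--Serre tree for the free product. Since the $H_i$ inject into $G$, the group $N$ acts freely on this tree, and the quotient is $\Lambda$. Thus $\Lambda$ is connected and $\pi_1(\Lambda)\cong N$. The normal generators of $N$ give finitely many closed edge-paths whose $G$-translates normally generate $\pi_1(\Lambda)$.

Pick a vertex $x_0$ of $X$, and set $f(g)=gx_0$ and $f(gH_i)=gx_i$. The edges of $\Lambda$ form finitely many free orbits, and $X$ is connected. We can therefore subdivide $\Lambda$ equivariantly, each edge into at least three, so that $f$ extends to an equivariant simplicial map $\Lambda\to X$. The subdivided graph is simplicial.

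Let $c$ be one of our closed edge-paths, which we may take to have length $\ell\geq 3$. Since $X$ is simply-connected, relative simplicial approximation \cite{zeeman} gives a triangulated disk with boundary vertices $w_j$ ($j\in\Z/\ell$), and a simplicial map of this disk to $X$ which restricts to $f\circ c$ on the boundary. Add a collar with new boundary vertices $z_j$ and triangles
$$\{z_j,z_{j+1},w_j\},\qquad \{z_{j+1},w_j,w_{j+1}\},$$
and send $z_j$ to the image of $w_j$. Call the enlarged disk $D$. For each $g\in G$, attach a copy of $D$ to $\Lambda$ along $gc$, and extend $f$ equivariantly over these copies. Let $Z$ be the result of doing this for each of the paths $c$.

The only boundary vertices of $D$ adjacent to $w_j$ are $z_j$ and $z_{j+1}$, and these are attached to distinct vertices of $\Lambda$. Every simplex of $D$ not in the boundary has an interior vertex. It follows that such simplices stay non-degenerate and have distinct vertex sets after the attaching, so $Z$ is a simplicial complex. By construction it is cocompact and simply-connected.

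\subsection{Quotients}\label{quotients}
In this subsection $Z$ is any simply-connected simplicial $G$-complex, and $f$ is any equivariant simplicial map from $Z$ to a contractible simplicial $G$-complex $X$ of dimension at most two. We show that $f$ factors equivariantly as
\begin{equation}\label{factorization}
Z\stackrel{q}{\longrightarrow}Y\stackrel{p}{\longrightarrow}X,
\end{equation}
where $q$ is a simplicial surjection, $Y$ is contractible, and $p$ is an immersion.

Given an equivalence relation $R$ on the vertices of $Z$, let $Z/R$ be the simplicial complex whose vertices are the equivalence classes and whose simplices are the images of simplices of $Z$. This complex is connected. A simplicial map $h$ defined on $Z$ determines the relation $R_h=\{(u,v): h(u)=h(v)\}$, and $Z/R_h$ is isomorphic to the subcomplex $h(Z)$. We call $R$ {\it good} if
\begin{enumerate}
\item[(a)] $R$ is $G$-invariant and contained in $R_f$,
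\item[(b)] the induced map $Z/R\to X$ is an immersion, and
\item[(c)] $Z/R$ is aspherical.
\end{enumerate}
An immersion is injective on each simplex, so (a) and (b) imply that $Z/R$ is a $G$-complex of dimension at most two. The relation $R_f$ is good, by the Asphericity Theorem applied to $f(Z)\subset X$.

We claim that the intersection $R$ of a non-empty chain $\{R_\alpha\}$ of good relations is good. Condition (a) is clear. Because the $R_\alpha$ form a chain, any finite set of vertices of $Z/R$ maps injectively to some $Z/R_\alpha$. In particular, two distinct vertices in a closed star of $Z/R$ go to distinct vertices in a closed star of some $Z/R_\alpha$, and hence to distinct vertices of $X$. This proves (b). Likewise every finite connected subcomplex of $Z/R$ embeds in one of the aspherical 2-complexes $Z/R_\alpha$, so it is aspherical by the Asphericity Theorem. Any map of a sphere $S^k$, $k\geq 2$, has image in such a subcomplex. This proves (c).

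By Zorn's lemma there is a minimal good relation $R$. Set $Y=Z/R$, and let $q$ and $p$ be the natural maps. It remains to see that $Y$ is contractible.

Let $\pi\colon\widetilde Y\to Y$ be the universal cover. Then $\widetilde Y$ is a contractible simplicial 2-complex and $\pi$ is an immersion. Since $Z$ is simply-connected, $q$ lifts to a simplicial map $\tilde q\colon Z\to\widetilde Y$. Put $R'=R_{\tilde q}$, so that $R'\subset R$. Two vertices are related by $R'$ exactly when $q$ sends the paths between them to null-homotopic loops in $Y$. As $q$ is equivariant, this description shows that $R'$ is $G$-invariant. The complex $Z/R'\cong\tilde q(Z)$ is immersed in $X$ by $p\circ\pi$, and it is aspherical by the Asphericity Theorem applied to $\tilde q(Z)\subset\widetilde Y$.

Thus $R'$ is good, and minimality gives $R'=R$. This says that $\pi$ maps $\tilde q(Z)$ isomorphically onto $Y$. So $Y$ is a retract of $\widetilde Y$ and is contractible, which establishes (\ref{factorization}).

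Now apply this to the complex $Z$ of Section~\ref{source}. Since $q$ is onto, $Y$ is cocompact. The image $y_i$ of the vertex $H_i\in G/H_i$ is fixed by $H_i$ and lies over $x_i$. This proves Theorem~\ref{resolution}.

\subsection{Free actions}\label{free}
Let $G$ be finitely presented, and let $\phi\colon G\to\pi_1(K)$ be a homomorphism, where $K$ is an aspherical 2-complex. Then $G$ acts through $\phi$ on the universal cover $X$ of $K$, which we make simplicial. Let $p\colon Y\to X$ be given by Theorem~\ref{resolution} with $m=0$.

Suppose that $g\in G$ fixes a vertex $y$ of $Y$. Then $\phi(g)$ fixes $p(y)$, so $\phi(g)=1$ and $p\circ g=p$. Since $g$ preserves the closed star of $y$ and $p$ is injective there, $g$ fixes this star pointwise. By connectedness $g$ acts trivially on $Y$. Hence the kernel $G_0$ of the action on $Y$ is contained in $\ker\phi$, and $G/G_0$ acts freely. The quotient $Y/G$ is then a finite aspherical 2-complex with fundamental group $G/G_0$. Collapsing a maximal tree gives a finite aspherical presentation of $G/G_0$.

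This proves Corollary~\ref{factor}(1). If $\phi$ is an isomorphism then $G_0=1$, and we obtain Theorem~\ref{finite}.

\subsection{Fixed sets}\label{fixed}
We next show that $X^F$ is contractible whenever $F$ is a finite group and $X$ is a contractible $F$-complex of dimension at most two. That $X^F$ is non-empty is the main theorem of \cite{SC2}, and we use the same reduction to finite complexes.

Assume $X$ is simplicial, and let $C$ be a finite, possibly empty, subgraph of $X^F$. Choose a non-empty finite connected $F$-invariant subgraph of $X$ containing $C$. By attaching $F$-orbits of disks along generators of its fundamental group, as in Section~\ref{source}, we obtain a finite simply-connected $F$-complex $Z\supset C$ which maps to $X$. Let $Y$ be the finite contractible complex given by (\ref{factorization}). The inclusion $C\to X^F$ factors through $Y^F$.

By the Fixed Point Theorem $Y^F$ is non-empty and acyclic, so $\pi_1(Y^F)$ is finitely generated and perfect. It is locally indicable by the Asphericity Theorem, and is therefore trivial. Since $C$ was arbitrary, $X^F$ is non-empty, connected and simply-connected. There are no 3-cells, so $H_2(X^F)$ injects into $H_2(X)=0$. Hence $X^F$ is contractible.

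\subsection{Infinite stabilizers}\label{stabilizers}
We now prove Theorem~\ref{core}. In an almost proper complex the fixed set of an infinite subgroup consists of vertices. An equivariant homotopy is therefore stationary on every vertex with infinite stabilizer. It follows that a $G$-homotopy equivalence between almost proper complexes restricts to an equivariant bijection between their sets of such vertices. Together with Brown's presentation, this shows that (1) implies (2).

Assume (2), and take $X$ to be simplicial. Let $x_1,\ldots,x_m$ represent the orbits in $\Sigma$, let $H_i$ be the stabilizer of $x_i$, and let $p\colon Y\to X$ and $y_i$ be given by Theorem~\ref{resolution}. The complex $Y$ is almost proper, since $p$ is an immersion. The stabilizer of $y_i$ contains $H_i$ and fixes $x_i$, so it equals $H_i$. Thus $p$ maps
$$\Sigma'=Gy_1\cup\cdots\cup Gy_m$$
bijectively onto $\Sigma$. Call a vertex of $Y$ {\it extra} if it has infinite stabilizer but is not in $\Sigma'$.

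Let $y$ be an extra vertex, with stabilizer $L$. We claim that $L$ acts cocompactly on a tree with finite stabilizers. Let $\Delta$ be the kernel of the augmentation $C_0(Y;\Q)\to\Q$. Since $Y$ is contractible, the sequence
\begin{equation}\label{chains}
0\to C_2(Y;\Q)\to C_1(Y;\Q)\to\Delta\to 0
\end{equation}
is exact. The two chain modules are finitely generated projective $\Q G$-modules, because $Y$ is cocompact and almost proper. The vertex $p(y)$ lies in $\Sigma$, so there is a unique $y'\in\Sigma'$ with $p(y')=p(y)$, and $L$ fixes $y'$. Hence there is a $\Q G$-homomorphism
$$\Q[G/L]\to\Delta,\qquad gL\mapsto gy-gy'.$$
Since $y$ and $y'$ are in different orbits, projection of $C_0(Y;\Q)$ onto the span of $Gy$ gives a left inverse. So $\Q[G/L]$ is a direct summand of $\Delta$. By (\ref{chains}), it is finitely presented and has projective dimension at most one.

Finite presentation implies that the kernel of $\Q G\to\Q[G/L]$ is generated by finitely many elements $l-1$ with $l\in L$. If $L_0$ is the subgroup generated by these $l$, then $\Q[G/L_0]\to\Q[G/L]$ is an isomorphism. Thus $L=L_0$ is finitely generated. The bound on projective dimension gives
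$$H^2(L;M)\cong \operatorname{Ext}^2_{\Q G}(\Q[G/L],M)=0$$
for every $\Q G$-module $M$. Every $\Q L$-module is a direct summand, over $\Q L$, of the $\Q G$-module induced from it. So $L$ has cohomological dimension at most one over $\Q$. By Dunwoody's theorem $L$ acts on a tree $T$ with finite stabilizers, and after subdividing it inverts no edge. As $L$ is finitely generated, we may replace $T$ by a cocompact invariant subtree. This proves the claim.

We use $T$ to remove the orbit of $y$. Subdivide $Y$ barycentrically twice, so that the original vertices have disjoint closed stars. The star of $y$ is the cone on a graph $B$, on which $L$ acts cocompactly with finite stabilizers. Finite subgroups of $L$ fix vertices of $T$, so there is an $L$-map from the vertices of $B$ to those of $T$. Extend it to $B$ by sending edges to geodesics, and let $W$ be the mapping cylinder of $B\to T$. Delete the open stars of the vertices $gy$, and glue in $G\times_L W$ along $G\times_L B$.

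Let $Y'$ be the result of doing this for each of the finitely many orbits of extra vertices. It is a cocompact, almost proper $G$-complex of dimension at most two, and its vertices with infinite stabilizer are exactly those of $\Sigma'$. Collapsing each of the inserted trees to a point gives an equivariant map $Y'\to Y$. These trees are disjoint contractible subcomplexes, so the map is an ordinary homotopy equivalence and $Y'$ is contractible.

Finally, consider the map $(Y')^H\to X^H$ induced by $Y'\to Y\to X$, for a subgroup $H$ of $G$. If $H$ is infinite this is the bijection $(\Sigma')^H\to\Sigma^H$. If $H$ is finite then both spaces are contractible, by Section~\ref{fixed}. An equivariant map of $G$-complexes which is a homotopy equivalence on every fixed set is a $G$-homotopy equivalence \cite[II.2]{tomdieck}. Hence (2) implies (1), and Theorem~\ref{core} is proved.

\subsection{The remaining corollaries}
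For $n\leq 1$ the group in Corollary~\ref{dimension} is finitely generated and free, and it is trivial if $n=0$. The case $n=2$ is Theorem~\ref{finite}, and the case $n\geq 3$ is \cite[Theorem VIII.7.1]{brownbook}.

For Corollary~\ref{deficiency}, let $K$ be the complex of a finite aspherical presentation of $G$, and $K'$ the complex of any finite presentation. The deficiencies of these presentations are $1-\chi(K)=b_1(G)-b_2(G)$ and $1-\chi(K')$. Schanuel's lemma, applied to the chain complexes of the universal covers, gives
$$\pi_2(K')\oplus(\Z G)^a\cong(\Z G)^b,\qquad b-a=\chi(K')-\chi(K).$$
Tensoring with the trivial module $\Q$ shows that $b\geq a$, so $K$ realizes the deficiency of $G$. Kaplansky proved that a surjective endomorphism of $(\Z G)^a$ is injective \cite{kaplansky}, so $b=a$ forces $\pi_2(K')=0$. Conversely, if $K'$ is aspherical then it is homotopy equivalent to $K$, and $b=a$.

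For Corollary~\ref{proper}, Theorem~\ref{core} gives a contractible cocompact $G$-complex $Y$ of dimension at most two with finite stabilizers. By Section~\ref{fixed} each finite subgroup $F$ has contractible fixed set, so $Y$ is a classifying space for proper actions. In particular $F$ is conjugate into one of finitely many finite vertex stabilizers. Each cell stabilizer contains only finitely many conjugates of $F$, so the normalizer of $F$ acts cocompactly on $Y^F$. Brown's presentation shows that it is finitely presented.

For Corollary~\ref{factor}(2), Theorem~\ref{resolution} gives a contractible cocompact $G$-complex whose stabilizers are subgroups of the original ones. These are virtually polycyclic, and hence of type $FP_\infty$. A group acting cocompactly on a contractible complex with stabilizers of type $FP_\infty$ is itself of type $FP_\infty$ \cite[Proposition 1.1]{brown87}. Since $G$ is finitely presented, it is of type $F_\infty$.

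\subsection{An example}
Let $G$ be the kernel of the map $F_2\times F_2\times F_2\to\Z$ which sends each of the six generators to $1$. This group is finitely presented but not of type $FP_3$ \cite{stallings,BB}. It acts freely on a product of three trees, so Theorems~\ref{finite}, \ref{core} and \ref{resolution} all fail in dimension three.

The group $G$ also acts on the product of the first two trees, and every cell stabilizer of this action is free of infinite rank. Theorem~\ref{resolution} gives a cocompact action on a contractible 2-complex with free stabilizers. If these were all finitely generated, $G$ would be of type $FP_\infty$. Thus one cannot require the stabilizers in Theorem~\ref{resolution} to be finitely generated.

\end{document}
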